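\documentclass[a4paper,oneside]{amsart}

\usepackage{geometry}
\usepackage[english]{babel}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\newtheorem{prop}[dfn]{Proposition}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{cor}[dfn]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[dfn]{Remark}

\newcommand{\R}{\mathbf{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\vx}{\mathsf{v}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\renewcommand{\tilde}{\widetilde}
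\renewcommand{\bar}{\overline}

\title{Free subgroups of Kazhdan groups of volume-preserving diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Tits alternative for groups with property (T) acting by smooth volume-preserving diffeomorphisms on a closed manifold of any dimension: the image is finite or contains a non-abelian free group. In particular, periodic Kazhdan groups act only through finite quotients.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

In 1972, Tits established the following dichotomy for linear groups. It contains Schur's theorem that a finitely generated periodic linear group is finite.

\begin{thm*}[\cite{tits}]
A finitely generated linear group is virtually solvable or contains the free group $F_2$.
\end{thm*}

The Zimmer program asks how much of the theory of linear groups survives for groups of diffeomorphisms of a closed manifold, especially when a volume is preserved (see \cite{fisher}). The dichotomy itself fails in $\Diff^\infty(\mathbf{S}^1)$, which contains Thompson's group $F$ \cite{ghyssergiescu}. The analogue of Schur's theorem is a question attributed to Ghys and Farb: must a finitely generated periodic group of transformations of a closed manifold be finite? Positive answers are known for special manifolds. Hurtado, Kocsard and Rodr\'iguez Hertz \cite{hkr} treat area-preserving groups of bounded exponent on $\mathbf{S}^2$, hyperbolic manifolds, and measure-preserving groups on tori. They also review the earlier results of Rebelo--Silva and Guelman--Liousse.

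Groups with Kazhdan's property (T) are central to this program, and many infinite ones contain no copy of $F_2$. There are Tarski monsters among them \cite{olshanskii}, as well as residually finite periodic groups \cite{ershov}. Fisher and Silberman \cite{fishersilberman} excluded volume-preserving actions, in every dimension, for groups which have no finite quotient and satisfy a fixed point property stronger than (T). Their hypothesis serves to produce a measurable invariant metric. Actions with such a metric are now completely understood, thanks to Lee and Miller.

\begin{thm*}[\cite{leemiller}, Theorem 1.4]
Let a countable group with property (T) act by $C^\infty$ diffeomorphisms on a closed connected manifold of dimension at least $2$, preserving a probability measure. If it preserves a measurable Riemannian metric, then it preserves a $C^\infty$ Riemannian metric.
\end{thm*}

They deduce that area-preserving actions of Kazhdan groups on surfaces are finite. From dimension $3$ on there need not be an invariant metric, as the action of $\mathrm{SL}(3,\mathbf{Z})$ on the torus shows. The present article deals with these non-isometric actions. Our main result is the following.

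\begin{thm}
\label{thm:main}
Let $M$ be a closed connected manifold with a smooth volume $m$. Let $\Gamma<\Diff^\infty(M,m)$ be a subgroup which, as a discrete group, has property (T). Then $\Gamma$ is finite or contains $F_2$.
\end{thm}

Nothing is assumed about the dimension, the topology of $M$, or the ergodicity of the action. The theorem applies for instance to Kazhdan groups of symplectomorphisms, or of isometries of a closed pseudo-Riemannian manifold. Since property (T) passes to quotients, it answers the volume-preserving case of the question of Ghys and Farb for Kazhdan groups, with no bound on the exponent.

\begin{cor*}
Let $\Gamma$ be a discrete Kazhdan group which is periodic or satisfies a law. Then every smooth volume-preserving action of $\Gamma$ on a closed connected manifold has finite image.
\end{cor*}

Let us explain the difficulty. If no metric is preserved, random products have a positive Lyapunov exponent. We then try to play ping-pong with long random words, as one does in linear groups \cite{aoun}, by following small unstable discs. On surfaces, the absence of zero exponents gives access to Katok's closing lemma, as in \cite{hkr}. In higher dimension there may be many zero exponents. Recent works on random dynamics allow them \cite{benardzhang,befrh,ddz}, but they assume uniform expansion properties and study typical words. We have to control \emph{every} word in two fixed elements. At each letter a disc may drift slightly in the neutral directions, and these errors could in the end carry it to a region where it is no longer expanded.

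We prevent this with exactly conserved quantities, namely $\Gamma$-invariant functions on $M\times M$. These are only measurable. The key step, Proposition \ref{prop:trace}, shows that after multiplication by a suitable weight they have traces on all unstable discs, with uniform estimates. Its proof combines the spectral gap with a monotonicity property of Bernstein polynomials. Our discs are standard pairs in the sense of Dolgopyat \cite{dolgopyat}. Steering them by a choice among many branches is the idea behind the blenders of Bonatti and D\'iaz \cite{bonattidiaz}. We also use the known device of deducing mixing for individual words from the two-point motion (see \cite{dewittdolgopyat}).

Both property (T) and the invariant volume are used throughout. We do not treat the question of Ghys and Farb without them.

\subsection*{Conventions and notations}

Manifolds and diffeomorphisms are $C^\infty$. We normalize $m(M)=1$ and put $d=\dim M$. If $d=1$, then $\Gamma$ is conjugate into $\mathrm{O}(2)$ and is finite, so we assume $d\geq2$. We fix an embedding $M\subset\R^D$, and extend maps defined on $M$ to a tubular neighbourhood by composing them with the nearest point projection. We write $\langle\cdot,\cdot\rangle$ for $L^2$ scalar products, $\|\xi\|_{\Lip}=\sup|\xi|+\Lip(\xi)$, and $\E$ for expectations.

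\section{Background}

We fix a finite symmetric generating set $S\ni1$ of $\Gamma$. A \emph{random word} has independent letters, uniformly distributed in $S$.

\subsection{Property (T) and invariant kernels}

We refer to \cite{bhv} for property (T). It provides $\kappa_0>0$ such that, in every unitary representation $\pi$ of $\Gamma$, a random word $g$ of length $n$ satisfies
\begin{equation}
\label{eq:gap}
\|\E\,\pi(g)-\Pi\|\leq \e^{-\kappa_0n}.
\end{equation}
Here and below, $\Pi$ is the orthogonal projection onto the invariant vectors. An amenable quotient of $\Gamma$ is finite, and free subgroups lift from quotients. So Tits' theorem gives the following.

\begin{lem}
\label{lem:finite}
If $\Gamma$ does not contain $F_2$, its finite-dimensional representations have finite image.
\end{lem}

We identify a kernel $K\in L^2(M\times M)$ with the operator $K\xi(x)=\int K(x,y)\xi(y)\,dm(y)$. We write $\bar K=\Pi K$, for the diagonal action on $M\times M$. The operator $\bar K$ is compact and commutes with $\Gamma$. It is the limit of the averages of the conjugates of $K$ by random words. We use Borel versions of invariant functions and kernels which are exactly invariant over an invariant set of full measure.

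Choose divergence-free vector fields $V_i$, finite in number, which span every tangent space. Let $\phi_z$ be the time-one map of $\sum z_iV_i$. Let $\vartheta_s$ be an even smooth probability density in the variable $z$, rescaled so as to be supported in $\{|z|\leq s\}$. For small $s$, set
\[
J_s\xi=\int\xi\circ\phi_z\ \vartheta_s(z)\,dz .
\]
This is a self-adjoint Markov operator, which also acts on measures. Since $z\mapsto\phi_z(x)$ is a submersion near $0$, its kernel is smooth and $\|J_s\|_{\Lip}\leq Cs^{-d-1}$. Moreover $|J_s\xi-\xi|\leq Cs\Lip(\xi)$, and $J_s\to\mathrm{id}$ strongly in $L^1$ and $L^2$. The operator $\bar{J_s}$ is self-adjoint and Markov too.

\subsection{Random products of diffeomorphisms}
\label{ss:pesin}

Let $g_n=s_n\cdots s_1$ be a random word, and let $\sigma_1\geq\sigma_2\geq\cdots$ denote singular values. For almost every $x$, almost surely, $\frac1n\log\sigma_i(D_xg_n)$ tends to the \emph{Lyapunov exponent} $\lambda_i(x)$. The functions $\lambda_i$ are $\Gamma$-invariant and their sum is zero.

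We need the following facts from Pesin theory (\cite{liuqian}, Chapters III, IV and VI, and \cite{arnold}, Chapter 7). Let $X$ be an invariant set on which exactly $u\geq1$ exponents are positive. For almost every random past $\omega=(\dots,s_{-2},s_{-1})$, almost every $x\in X$ lies on a smooth $u$-dimensional \emph{unstable manifold} $W^u(\omega,x)$. Its points are asymptotic under the maps $(s_{-1}\cdots s_{-n})^{-1}$, which contract $T_xW^u(\omega,x)$ at exponential rate at least $\lambda_u(x)$. There are measurable partitions of $X$, depending measurably on $\omega$, such that the atom of almost every $x$ is a neighbourhood of $x$ in $W^u(\omega,x)$. The conditional measures of $m$ on the atoms have positive continuous densities with respect to the Riemannian volume of these manifolds.

\section{Proof of the main theorem}

We assume that $\Gamma$ does not contain $F_2$, and we prove that it is finite. Section \ref{ss:zero} treats the case where all exponents vanish. In the remaining case we construct a free subgroup, which is a contradiction. Section \ref{ss:plaques} describes the unstable discs. Sections \ref{ss:trace} and \ref{ss:equi} contain the two main estimates. They are combined in Section \ref{ss:move}, and the free group is built in Section \ref{ss:free}.

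\subsection{The case of vanishing exponents}
\label{ss:zero}

The next lemma goes back to ideas of Furstenberg and Zimmer (see \cite{zimmer}). We recall the argument.

\begin{lem}
If $\lambda_1=0$ almost everywhere, then $\Gamma$ preserves a measurable Riemannian metric.
\end{lem}

\begin{proof}
Let $X$ be an invariant set of positive measure. Let $\mathcal F$ be the bundle of frames of volume $1$ over $X$, with its natural infinite invariant measure. The set $\mathcal F_t$ of frames of norm at most $t$ has measure bounded by a polynomial in $t$. Fix $t_0$ such that $\mathcal F_{t_0}$ has positive measure, and let $\epsilon>0$. For large $n$, a random word of length $n$ sends on average half of $\mathcal F_{t_0}$ into $\mathcal F_{\e^{\epsilon n}}$. For small $\epsilon$ this contradicts \eqref{eq:gap}, unless $L^2(\mathcal F)$ contains an invariant vector $\xi\neq0$.

Over an invariant subset of $X$ of positive measure, $|\xi|^2$ gives an equivariant family of probability measures on the symmetric spaces of unimodular scalar products on $T_xM$. Each such measure determines a point. Indeed, let $t$ be the infimum of the radii of the balls of mass $>1/2$. The centres of those of radius $t+1$ form a bounded set, and we take its circumcentre. We conclude by exhaustion.
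\end{proof}

In this case, the theorem of Lee and Miller embeds $\Gamma$ in a compact Lie group. By Lemma \ref{lem:finite}, $\Gamma$ is finite.

From now on we assume that there are $u\in\{1,\dots,d-1\}$, $\lambda>0$ and an invariant set $X$ of positive measure on which $\lambda_u>\lambda$ and $\lambda_{u+1}\leq0$.

\subsection{Blocks and plaques}
\label{ss:plaques}

\subsubsection{The parameters}

A \emph{block} is an element of $W=S^N$. We use the same letter for a block, or a sequence of blocks $f=(b_1,\dots,b_n)$, and for the diffeomorphism $b_n\circ\dots\circ b_1$ that it defines. Random blocks are independent and uniform. Fix $L\geq\lambda$ such that $R=\e^{LN}$ bounds $|W|$ and the first two derivatives of all blocks. For $n$ random blocks, the bound in \eqref{eq:gap} is $R^{-\kappa n}$, where $\kappa=\kappa_0/L$.

The construction depends on $N$ and on a number $\epsilon\in(0,\lambda/100)$. \emph{All the other constants, in particular the exponents of $R$ and the numbers of blocks that we fix, are independent of $\epsilon$ and $N$.} We take $\epsilon$ small in terms of these constants, and then $N$ large. The letter $C$ denotes constants depending only on the data fixed so far. A term $o(1)$ tends to $0$ as $N\to\infty$, uniformly in the blocks, plaques and functions involved.

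\begin{lem}
\label{lem:kernel}
Given $A$ and $B$, there is $A'$ such that every kernel with $\|K\|_{\Lip}\leq R^A$ has the following properties.
\begin{enumerate}
\item If $\|\xi\|_2\leq1$, then $\bar K\xi$ is within $R^{-B}$ in $L^2$ of a function of Lipschitz norm at most $R^{A'}$. This function is non-negative if $K$ and $\xi$ are.
\item If $s\leq R^{-A'-B-1}$, then $\|(1-\bar{J_s})\bar K\|\leq3R^{-B}$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), replace $\bar K$ by $\E K(gx,gy)$, where $g$ consists of $n\geq(A+B)/\kappa$ random blocks. It follows that $\|(1-J_s)\bar K\|\leq3R^{-B}$. As $\bar K$ commutes with $\Gamma$, the same bound holds for the conjugates of $J_s$. Averaging gives (2).
\end{proof}

\subsubsection{The weights}

A block $b$ is \emph{split} at $x$ if $\sigma_u(D_xb)\geq\e^{\lambda N}$ and $\sigma_{u+1}(D_xb)\leq\e^{\epsilon N}$. We then denote by $E'(x,b)\subset T_xM$ the most expanded $u$-plane, and by $E(bx,b)$ its image. Let $\mathcal G(a,b)$ be the set of $x$ such that $a$ is split at $a^{-1}x$, $b$ is split at $x$, and the orthogonal projection $E(x,a)\to E'(x,b)$ has Jacobian at least $\e^{-\epsilon N}$. Put
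\[
\chi(x,a,b)=\max\big(0,\,1-R^4\dist(x,\mathcal G(a,b))\big),\qquad \varphi_0(x)=1-\E_{a,b}\,\chi(x,a,b).
\]
For $f=(b_1,\dots,b_n)$, and with $b_0=a$, put $\chi_f(x,a)=\prod_{i=0}^{n-1}\chi(b_i\cdots b_1x,b_i,b_{i+1})$.

\begin{lem}
\label{lem:typical}
We have $\int_X\varphi_0\,dm=o(1)$.
\end{lem}

\begin{proof}
Take $x\in X$, $a$ and $b$ at random. With probability $1-o(1)$, the blocks $a$ and $b$ are split at $a^{-1}x$ and $x$, and
\[
\|\wedge^uD_{a^{-1}x}(ba)\|\geq\e^{-\epsilon N/2}\,\|\wedge^uD_xb\|\,\|\wedge^uD_{a^{-1}x}a\| .
\]
After normalization, the last two operators are within $\e^{(\epsilon-\lambda)N}$ of operators of rank one. The norm of the product of these is the Jacobian of $E(x,a)\to E'(x,b)$. Hence $x\in\mathcal G(a,b)$.
\end{proof}

A \emph{weight} for $(a,b)$ is an $R^5$-Lipschitz function $M\to[0,1]$ which vanishes wherever $\chi(\cdot,a,b)$ does. A \emph{test function} for the block $b_0$, of length at most $n$ and order $A\geq5$, is a convex combination of functions
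\[
x\longmapsto\prod_{i=0}^{n'}w_i(b_i\cdots b_1x),\qquad n'\leq n,
\]
where $w_i$ is a weight for $(b_i,b_{i+1})$ if $i<n'$, and $w_{n'}:M\to[0,1]$ is $R^A$-Lipschitz. The order is $5$ unless otherwise stated.

\subsubsection{Plaques and their descendants}

Let $r=R^{-10}$.

\begin{dfn}
Let $T\subset\R^D$ be a linear $u$-plane, and let $B_t\subset T$ be the balls of radius $t$ around some point. An \emph{$a$-plaque} is a subset $P\subset M$ which is the graph of a map $\psi:B_{3r}\to T^\perp$ with $|D\psi|\leq R^{-6}$ and $|D^2\psi|\leq R$, subject to the following condition. If $x$ is within $2R^{-4}$ of the centre of $P$ and $E(x,a)$ is defined, then the angle between $T$ and $E(x,a)$ is at most $\e^{-\lambda N/2}$.

For $\Delta\leq r^2$, a \emph{$\Delta$-neighbour} of $P$ is a subset $\tilde P\subset M$ which is the graph of a map $\tilde\psi:B_{2r}\to T^\perp$ with $|\tilde\psi-\psi|\leq\Delta$ and $|D^2\tilde\psi|\leq2R$.
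\end{dfn}

By interpolation, $|D\tilde\psi-D\psi|\leq CR\sqrt\Delta$. A \emph{density} on these graphs is a Lipschitz function $\varrho\geq0$ on $T$ supported in $B_r$. We put $\|\varrho\|=\int\varrho+r\int|\nabla\varrho|$, and we write $\varrho_P$, $\varrho_{\tilde P}$ for the lifts of the measure $\varrho$ to the graphs. Let $\theta$ be a fixed radial smooth probability density, rescaled so as to be supported in $B_{r/2}$.

\begin{rem}
\label{rem:adapted}
Suppose that $T\subset T_qM$ and $\|D_qa^{-1}|_T\|\leq\e^{-3\lambda N/4}$. Then the angle condition holds for all $x$ within $3R^{-4}$ of $q$. Indeed, the derivatives of $a$ at $a^{-1}q$ and $a^{-1}x$ differ by $O(R^{-2})$. So a unit vector of $T$ is within $(\e^{\epsilon N}+1)\e^{-3\lambda N/4}$ of $E(x,a)$.
\end{rem}

\begin{lem}
\label{lem:step}
Let $P$ be an $a$-plaque with centre $p$, and let $\tilde P$ be a $\Delta$-neighbour, with $\e^{5\epsilon N}\Delta\leq r^2$. Let $w$ be a weight for $(a,b)$ which does not vanish identically on $P\cup\tilde P$. Put $T'=D_pb(T_pP)$.
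\begin{enumerate}
\item The block $b$ expands the vectors tangent to $P$ and $\tilde P$ by at least $\e^{3\lambda N/4}$. The images $b(P)$ and $b(\tilde P)$ are graphs over $T'$. Let $\Theta:B_{3r}\to T'$ and $\tilde\Theta:B_{2r}\to T'$ be the induced maps.
\item Let $y\in T'$ be within $r$ of $\Theta(B_r)\cup\tilde\Theta(B_r)$. Over the balls centred at $y$, the graph $b(P)$ contains a $b$-plaque $P_y$, and $b(\tilde P)$ contains an $\e^{5\epsilon N}\Delta$-neighbour of $P_y$.
\item For a density $\varrho$, the measures $b_*(w\varrho_P)$ and $b_*(w\varrho_{\tilde P})$ are the lifts of functions $\varrho'$ and $\tilde\varrho'$ on $T'$ such that
\[
r\!\int|\nabla\varrho'|,\ \ r\!\int|\nabla\tilde\varrho'|\leq\e^{-\lambda N/2}\|\varrho\|,\qquad\int|\varrho'-\tilde\varrho'|\leq R^3\sqrt\Delta\,\|\varrho\| .
\]
\end{enumerate}
\end{lem}

\begin{proof}
There is $x\in\mathcal G(a,b)$ within $2R^{-4}$ of $p$, and near $P$ we have $Db=D_xb+O(R^{-3})$. A unit vector tangent to $P$ or $\tilde P$ projects to $E'(x,b)$ with norm at least $\e^{-\epsilon N}/2$. This gives the expansion. It also shows that each unit vector of $\R^D$ is, modulo the tangent space, a vector of $E'(x,b)^\perp$ of norm at most $3\e^{\epsilon N}$. So the map induced by $Db$ between normal spaces has norm at most $\e^{3\epsilon N}$. The second fundamental forms of the images are therefore bounded by
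\[
\e^{-3\lambda N/2}\big(R+2R\e^{3\epsilon N}\big)\leq R/4 .
\]
The derivatives of $\eta\mapsto b(\eta+\psi(\eta))$ and $\eta\mapsto b(\eta+\tilde\psi(\eta))$ stay within $CR^{-8}$ of one strongly expanding linear map $T\to T'$. Hence both images are graphs over $T'$ of slope at most $R^{-7}$. For the same reason, $\Theta(B_{2r})$ and $\tilde\Theta(B_{2r})$ contain the $10r$-neighbourhood of $\Theta(B_r)\cup\tilde\Theta(B_r)$. Remark \ref{rem:adapted}, with $q=b(p)$, shows that $P_y$ is a $b$-plaque.

The point $b(\eta+\tilde\psi(\eta))$ is within $R\Delta$ of $b(\eta+\psi(\eta))$, and within $\e^{3\epsilon N}\Delta+R\Delta^2$ of the tangent plane to $b(P)$ there. Its distance to $b(P)$ is thus at most $\e^{3\epsilon N}\Delta+CR^3\Delta^2$. This proves (1) and (2).

The first estimate of (3) follows by differentiating $\varrho'=(w\varrho/\mathrm{Jac}\,\Theta)\circ\Theta^{-1}$, because $|\nabla\log\mathrm{Jac}\,\Theta|\leq CR^2$ and $\Lip(w)\leq R^5$. The same applies to $\tilde\varrho'$. Finally, $\Theta^{-1}\tilde\Theta$ moves points by at most $R\Delta$, its derivative is within $CR^2\sqrt\Delta$ of the identity, and the values of $w$ on the two graphs differ by at most $R^5\Delta$. Thus $\int|\varrho'-\tilde\varrho'|\leq C(R\Delta/r+R^2\sqrt\Delta)\|\varrho\|$, and $\Delta/r\leq\sqrt\Delta$.
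\end{proof}

We call the $P_y$ \emph{descendants} of $P$ along $b$. By iteration we define descendants along a sequence $f$ of blocks. They are contained in $f(P)$, and $f^{-1}$ contracts their tangent vectors.

To iterate the lemma we split $\varrho'=\int\varrho'\,\theta(\cdot-y)\,dy$, and likewise $\tilde\varrho'$. By (3),
\begin{gather}
\label{eq:split}
\int\|\varrho'\,\theta(\cdot-y)\|\,dy\leq C\!\int\!\varrho+\e^{-\lambda N/2}\|\varrho\|,\\
\label{eq:freeze}
\iint|\varrho'(\eta)-\varrho'(y)|\,\theta(\eta-y)\,d\eta\,dy\leq\e^{-\lambda N/2}\|\varrho\| .
\end{gather}

\begin{cor}
\label{cor:shadow}
Let $P$ be an $a$-plaque, and let $\Psi$ be a test function for $a$, of length at most $n$ and order $A$. If $\tilde P$ is a $\Delta$-neighbour and $\e^{5\epsilon Nn}\Delta\leq r^2$, then $|\theta_P(\Psi)-\theta_{\tilde P}(\Psi)|\leq CR^A\e^{3\epsilon Nn}\sqrt\Delta$. Moreover, for all $n$ and $s$,
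\[
|\theta_P(\Psi)-\theta_P(J_s\Psi)|\leq R^{A+6}\,\e^{3\epsilon Nn}\sqrt s .
\]
\end{cor}

\begin{proof}
Let $D_n(\Delta)$ be the supremum of $|\varrho_P(\Psi)-\varrho_{\tilde P}(\Psi)|/\|\varrho\|$ over all such data. Then $D_0(\Delta)\leq R^A\Delta$. For a product with $n\geq1$ weights, Lemma \ref{lem:step} and \eqref{eq:split} give the bound $R^3\sqrt\Delta+CD_{n-1}(\e^{5\epsilon N}\Delta)$. By induction, $D_n(\Delta)\leq R^A\e^{3\epsilon Nn}\sqrt\Delta$.

The second bound exceeds $1$ unless $C\e^{5\epsilon Nn}s\leq r^2$. In that case, for $|z|\leq s$, the measure $(\phi_z)_*\theta_P$ is carried by a $Cs$-neighbour of $P$. Its density is within $Cs/r\leq C\sqrt s$ of $\theta$ in $L^1$, and we apply the first bound.
\end{proof}

\begin{cor}
\label{cor:mixture}
Let $\tilde P$ be a $\Delta$-neighbour of an $a$-plaque $P$, and let $f\in W^n$, with $n\geq1$ and $\e^{5\epsilon Nn}\Delta\leq r^2$. Up to an error of total variation $o(1)\int\varrho+\e^{-\lambda Nn/2}\|\varrho\|$, the measure $f_*(\chi_f(\cdot,a)\varrho_{\tilde P})$ is a positive combination of measures $\theta_{\tilde P'}$. Here each $\tilde P'$ is an $\e^{5\epsilon Nn}\Delta$-neighbour of a descendant $P'$ of $P$ along $f$.
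\end{cor}

\begin{proof}
Use \eqref{eq:split} at the first $n-1$ steps. The pieces obtained have total norm at most $2C\int\varrho+\e^{-\lambda N(n-1)/2}\|\varrho\|$. Use \eqref{eq:freeze} at the last step.
\end{proof}

We now fix
\[
J=J_{R^{-40}},\qquad Q=\bar J,\qquad\beta=\Pi\varphi_0,\qquad A_0=40(d+2).
\]
The kernel $Q$ and the function $\beta$ are our conserved quantities.

\begin{cor}
\label{cor:smooth}
Given $A$, the following holds for $n$ large enough. Let $\xi\geq0$ satisfy $\int\xi\,dm\leq2$ and $\|\xi\|_{\Lip}\leq R^A$. Let $f=(b_1,\dots,b_n)$, and let $\Psi$ be a test function for $b_n$ of bounded length. Then, for every block $a$,
\[
\int\xi\ \chi_f(\cdot,a)\ (\Psi-J\Psi)\circ f\ dm=o(1).
\]
\end{cor}

\begin{proof}
Cut $\xi$ with a partition of unity at scale $r/10$. Consider a piece whose support contains a point $q$ with $\chi(q,a,b_1)>0$, and take $x\in\mathcal G(a,b_1)$ within $R^{-4}$ of $q$. The image $T\subset T_qM$ of $E'(a^{-1}x,a)$ under $D_{a^{-1}q}a$ satisfies the hypothesis of Remark \ref{rem:adapted}. Near $q$, the manifold $M$ is a graph over $T_qM$, and its slices over the affine planes parallel to $T$ are $a$-plaques. By Fubini's theorem, the relevant pieces of $\xi m$ form a combination of measures $\varrho_P$ of total norm at most $CR^A$. Apply Corollary \ref{cor:mixture} with $\Delta=0$, and then Corollary \ref{cor:shadow}.
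\end{proof}

\subsection{Traces of invariant kernels on plaques}
\label{ss:trace}

\subsubsection{The killed random walk}

Let $\mu$ be an ergodic component of $m\times m$ for the diagonal action. Write $\|\cdot\|_\mu$ for the norm of $L^2(M\times M\times W)$ defined by $\mu$ and the uniform probability on $W$. Consider the operator
\[
\cL\xi(x,y,a)=\E_b\ \chi(x,a,b)\,\xi(bx,by,b).
\]
Let $\cA$ be the same operator with $\chi$ replaced by $1$. Then $0\leq\cL\leq\cA$ and $\|\cA^n-\Pi\|\leq R^{-\kappa(n-1)}$.

\begin{lem}
\label{lem:spectral}
There is an absolute integer $\nu$ with the following property. For each $\mu$ there are $\Lambda\in[0,1]$, a function $H\geq0$ with $\|H\|_\mu\leq C$, and a positive linear form $\ell$ with $\ell(1)=1$ and $\|\ell\|\leq C$, such that
\[
\cL^\nu H=\Lambda^{1/2}H,\qquad\|\cL^{\nu j}\xi-\Lambda^{j/2}\ell(\xi)H\|_\mu\leq C\,36^{-j}\|\xi\|_\mu\quad(j\geq1).
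\]
As $\mu$ varies, $\Lambda$ is a measurable function of $x$ alone, and $H$ is a measurable function of $(x,a)$ alone.
\end{lem}

\begin{proof}
The operator $\mathcal D=\cA^2-\cL^2$ is positive. Let $\alpha=\langle\mathcal D1,1\rangle$. If $\xi\geq0$ is a unit vector, then $\xi1_{\xi>t}$ has integral at most $1/t$. So for non-negative unit vectors $\xi,\xi'$ and all $t>0$,
\[
\langle\mathcal D\xi,\xi'\rangle\leq t^2\alpha+2/t+2R^{-\kappa}.
\]
Hence there is an absolute $\alpha_0>0$ such that $\alpha\leq\alpha_0$ implies $\|\cL^2-\Pi\|\leq1/100$. In that case, perturbation theory gives a simple real eigenvalue $\Lambda_0\in[0.99,1]$ of $\cL^2$. Its projection $\Pi_0$ satisfies $\|\Pi_0-\Pi\|\leq1/10$ and $\|\cL^{2j}-\Lambda_0^j\Pi_0\|\leq C2^{-j}$. In particular $\Pi_0=\lim\Lambda_0^{-j}\cL^{2j}$ is positive. We set $H=\Pi_01$, $\Pi_0\xi=\ell(\xi)H$ and $\Lambda=\Lambda_0^\nu$.

If $\alpha>\alpha_0$, then $\|\cL^2\|\leq1-c$ for an absolute $c>0$. Otherwise there are non-negative unit vectors with $\langle\cA^2\xi,\xi'\rangle\geq\langle\cL^2\xi,\xi'\rangle\geq1-c$. Both are then within $(2c+2R^{-\kappa})^{1/2}$ of the constant $1$, which forces $\alpha\leq\alpha_0$ if $c$ is small. In this case we take $\Lambda=0$ and $H=0$, and $\ell$ is the integral.

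A large even $\nu$ suits both cases. Finally, $\alpha$, $\Lambda$ and $H$ are determined by the functions $\cL^n1$, which do not involve $y$, and by the first marginal of $\mu$, which is the ergodic component of $x$.
\end{proof}

\subsubsection{The trace estimate}

We say that a kernel $K\geq0$ is \emph{admissible} if $\|K\|_{\Lip}\leq R^{A_0}$ and $K1\leq1$. The kernels $J$, $\varphi_0(x)$ and $1$ are admissible. The second one satisfies $\bar K1=\beta$.

\begin{prop}
\label{prop:trace}
There are constants $A_1$, $k_1$, $n_0$ and a function $H^*\geq0$ in $L^2(M\times W)$ with the following properties. Put
\[
\rho_k=R^{-2A_1-20-k\sqrt\epsilon},\qquad Z(x,a)=\E_{g\in W^{n_0}}\,\chi_g(x,a).
\]
Let $P$ be any $a$-plaque, and let $v_k$ be the density of $J_{\rho_k}\theta_P$ with respect to $m$. Write $H^*$ and $Z$ for $H^*(\cdot,a)$ and $Z(\cdot,a)$.
\begin{enumerate}
\item For $k>k_1$, we have $\langle v_k,H^*\rangle\leq C$.
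\item If $K$ is admissible, $\varphi:M\to[0,1]$ is measurable and $l\geq k>k_1$, then
\[
|\langle v_k-v_l,\,H^*\,\bar K\varphi\rangle|\leq C/k+C/R .
\]
\item If $k\sqrt\epsilon\leq1$, then $\langle v_k,(Z-144H^*)_+\rangle\leq1/100$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\cT=\cL^{2\nu}$. Fix $n\geq(A_0+1)/\kappa$ and put $K'=\cA^nK$. This is a kernel with $0\leq K'\leq R^{A_0}$ and $K'1\leq1$. It satisfies $\|K'\|_{\Lip}\leq R^{A_1}$ with $A_1=A_0+n+1$, and $\|K'-\bar K\|_\mu\leq1/R$ for almost every $\mu$. We study the numbers
\[
s_j=\iint\cT^jK'(x,y,a)\,\varphi(y)\,dm(y)\,d\theta_P(x)\ \in[0,1].
\]

\emph{Step 1: the $s_j$ are almost moments.} The inner integral is a test function of length $2\nu j$ and order $A_1$. For $j\leq k+1$, Corollary \ref{cor:shadow} shows that replacing $\theta_P$ by $v_km$ changes $s_j$ by at most
\[
R^{-4}\,\e^{6\nu\epsilon N(k+1)}\,R^{-k\sqrt\epsilon/2}\leq6^{-k}.
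\]
The result of this replacement is $\langle\hat v,\cT^jK'\rangle$, where $\hat v(x,y,b)=|W|\,v_k(x)\varphi(y)1_{b=a}$. Since $\hat v\leq CR\rho_k^{-d-1}$, there are constants $k_1\geq6$ and $j_1$ such that
\begin{equation}
\label{eq:mixed}
\|\cA^{*\nu j}\hat v-\Pi\hat v\|_2\leq R^{-A_0}
\end{equation}
in each of two cases: when $k\geq k_1$ and $j\geq k/2$, and when $k\sqrt\epsilon\leq1$ and $j\geq j_1$.

On each ergodic component, positivity gives
\[
|\cT^jK'-\Lambda^j\ell(K')H|\leq\cA^{\nu j}\,|\cL^{\nu j}K'-\Lambda^{j/2}\ell(K')H| .
\]
We have $\|K'\|_\mu\leq\min(\bar K+1,R^{A_0})$ and $\langle\Pi\hat v,\bar K+1\rangle\leq2$. So under \eqref{eq:mixed}, the mean of $\|\cA^{*\nu j}\hat v\|_\mu\|K'\|_\mu$ over the components is at most $3$. Lemma \ref{lem:spectral} now yields
\begin{equation}
\label{eq:main}
\big\langle\hat v,\,|\cT^jK'-\Lambda^j\ell(K')H|\big\rangle\leq C\,36^{-j}.
\end{equation}

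Consider $\ell(K')$ as an invariant kernel. It is non-negative, and uniformly within $C/R$ of $\bar K$. Let $m_k$ be the image under $\Lambda:M\to[0,1]$ of the positive measure $H(\cdot,a)\,(\ell(K')\varphi)\,v_k\,m$. We have shown that, for $k\geq k_1$,
\begin{equation}
\label{eq:moments}
s_j=\int t^j\,dm_k(t)+O(6^{-k})\qquad\text{whenever }k/2\leq j\leq k+1 .
\end{equation}

\emph{Step 2: comparison of the scales.} Let $p_{k,i}(t)=\binom kit^i(1-t)^{k-i}$, and let $\mathcal B_kh=\sum_ih(i/k)\,p_{k,i}$ be the Bernstein polynomials of a function $h$. We use the classical identity (\cite{devorelorentz}, Chapter 10)
\[
\mathcal B_kh-\mathcal B_{k+1}h=\frac{t(1-t)}{k(k+1)}\sum_{i=0}^{k-1}h\Big[\frac ik,\frac{i+1}{k+1},\frac{i+1}k\Big]\,p_{k-1,i},
\]
where the brackets denote divided differences. Take $h_1=(t-\frac12)_+$ and $h_2=(t-\frac23)_+^2$. By convexity, $\mathcal B_kh_1$ decreases to $h_1$. The divided differences of $h_2$ lie in $[0,1]$, and for $k\geq6$ they vanish unless $h_1(i/(k-1))\geq1/10$. Therefore
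\begin{equation}
\label{eq:bernstein}
0\leq\mathcal B_kh_2-\mathcal B_{k+1}h_2\leq Ck^{-2}\,\mathcal B_{k-1}h_1,\qquad0\leq\mathcal B_kh_2-h_2\leq Ck^{-1}\,\mathcal B_{k-1}h_1 .
\end{equation}

For $h\in\{h_1,h_2\}$, the polynomial $\mathcal B_kh$ involves only the monomials $t^j$ with $k/2<j\leq k$. The absolute values of its coefficients sum to at most $3^k$. Let $I_k(h)$ be the number obtained by substituting $s_j$ for $t^j$. By \eqref{eq:moments},
\[
I_l(h)=m_k(\mathcal B_lh)+O(2^{-k})\qquad\text{for }l=k-1,\,k,\,k+1 .
\]
In particular $I_{k+1}(h_1)\leq I_k(h_1)+C2^{-k}$. Since $I_{k_1}(h_1)\leq3^{k_1}$, we get $m_k(\mathcal B_{k-1}h_1)\leq C$ for all $k>k_1$. Then \eqref{eq:bernstein} gives $|I_k(h_2)-I_{k+1}(h_2)|\leq Ck^{-2}$ and $|I_k(h_2)-m_k(h_2)|\leq C/k$. As $h_2\leq h_1$, we conclude that
\[
m_k(h_2)\leq C,\qquad|m_k(h_2)-m_l(h_2)|\leq C/k\qquad(l\geq k>k_1).
\]
Put $H^*=h_2(\Lambda)H$. The first bound, for $K=1$ and $\varphi=1$, is (1). The second one gives (2), because $|\ell(K')-\bar K|\leq C/R$.

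\emph{Step 3: the survival probability.} Take $K=1$, $\varphi=1$ and $n_0=2\nu j$ with $j\geq j_1$, so that $Z=\cT^j1$. By \eqref{eq:main}, $\langle v_k,|Z-\Lambda^jH|\rangle\leq C36^{-j}$. Where $\Lambda\geq3/4$, we have $H\leq144H^*$. The set where $\Lambda<3/4$ contributes to $\langle v_k,\Lambda^jH\rangle$ at most
\[
(3/4)^{j/2}\,\langle\hat v,\cL^{\nu j}H\rangle\leq(3/4)^{j/2}\,\langle\cA^{*\nu j}\hat v,H\rangle\leq C(3/4)^{j/2}.
\]
A large constant $j$ gives (3).
\end{proof}

\subsection{Equidistribution along a random edge}
\label{ss:equi}

An \emph{edge} is a sequence $f\in W^\tau$, where $\tau$ is a constant to be fixed. For a block $a$ and an edge $f$, put
\[
\Phi_{a,f}=\tfrac12\big(\chi_f(\cdot,a)+Z(\cdot,a)\big).
\]
This is a test function for $a$. The next proposition bounds its defect in terms of the conserved quantities.

\begin{prop}
\label{prop:equi}
Given $A$, there is $C_*$ such that the following holds for every large enough $\tau$. There are functions $\varphi_{f,f'}:M\to[0,1]$, indexed by the pairs of edges, with $\E\int_X\varphi_{f,f'}\,dm=o(1)$. For a proportion $1-o(1)$ of the pairs $(f,f')$ we have, denoting by $c$ the last block of $f$,
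\begin{equation}
\label{eq:equi}
\langle v,(1-\Phi_{c,f'})\circ f\rangle\leq C_*\,\langle v,\ \beta+(Q\varphi_{f,f'})\circ f\rangle+o(1)
\end{equation}
simultaneously for all $v\geq0$ with $\int v\,dm\leq1$ and $\|v\|_{\Lip}\leq R^A$.
\end{prop}

\begin{proof}
Write $\Phi=\Phi_{c,f'}$.

\emph{Step 1: averaging $v$ with an invariant kernel.} Take a partition of unity $(e_i)$ at scale $R^{-A-1}$. It has $O(R^{d(A+1)})$ elements, each of Lipschitz norm $O(R^{A+1})$. Each $v$ is uniformly within $C/R$ of a combination of the $e_i$ with coefficients in $[0,R^A]$. Put $B=(d+1)(A+1)$. By Lemma \ref{lem:kernel}, there is a fixed power $s$ of $1/R$ such that $Q'=\bar{J_s}$ satisfies
\[
\|(1-Q')\bar K\|\leq R^{-4B}\qquad\text{for }K=e_i\otimes e_i,\ \ K=J,\ \ K=\varphi_0(x).
\]
Write $f=c\circ f_0$ and $\xi=(1-Q')(\Phi\circ c)$. The function $\xi$ does not depend on $f_0$. By \eqref{eq:gap} in $L^2(M\times M)$,
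\[
\E_{f_0}\langle e_i,\xi\circ f_0\rangle^2=\langle(\bar{e_i\otimes e_i})\,\xi,\xi\rangle+O(R^{-\kappa(\tau-1)})\leq CR^{-4B}
\]
if $\tau$ is large. By Chebyshev's inequality, a proportion $1-o(1)$ of the pairs $(f,f')$ satisfy $|\langle e_i,\xi\circ f_0\rangle|\leq R^{-B}$ for all $i$. For such a pair and any $v$, put $\bar v=Q'(v\circ f^{-1})$. Then
\[
\langle v,(1-\Phi)\circ f\rangle=\langle\bar v,1-\Phi\rangle+o(1),\qquad\langle v,\beta+(Q\varphi)\circ f\rangle=\langle\bar v,\beta+Q\varphi\rangle+o(1)
\]
for every $\varphi:M\to[0,1]$. So it suffices to bound $\langle\bar v,1-\Phi\rangle$.

We have $0\leq\bar v\leq R^A$. Since $Q'$ commutes with $\Gamma$, Lemma \ref{lem:kernel} gives $A'$ such that \emph{every} translate $\bar v\circ\gamma$ is within $1/R$ in $L^2$ of a non-negative function of Lipschitz norm at most $R^{A'}$. Fix $n$ such that Corollary \ref{cor:smooth} applies to $A'$, and such that $\kappa(n-1)>A+A_0$. Note that $n$ does not depend on $\tau$.

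\emph{Step 2: inserting $J$ in the past.} Take random blocks $b_0,\dots,b_{3n}$ and an independent point $x_{3n}$ distributed according to the finite measure $\bar v\,m$. In this step, $\E$ is the integral over all these data. Define the points $x_i$ by $x_i=b_ix_{i-1}$, and put $\chi_i=\chi(x_i,b_i,b_{i+1})$. For $i\leq2n$, averaging over $b_{i+2},\dots,b_{3n}$ makes the density of $x_{i+1}$ equal to $\Pi\bar v$, up to $o(1)$ in $L^2$. Hence
\begin{equation}
\label{eq:loss}
\E(1-\chi_i)=\langle\bar v,\beta\rangle+o(1)\qquad(0\leq i\leq2n).
\end{equation}

The function $\Phi$ is a convex combination of functions $\chi_h(\cdot,c)$. Multiply each of these by $\chi(\cdot,b_{3n},b)$, where $b$ is the first block of $h$, and call the result $\Phi'$. Let $g=b_{2n}\cdots b_{n+1}$ and $g'=b_{3n}\cdots b_{2n+1}$. For fixed blocks, define $\Omega$ and two functions $G$, $\Psi$ on $M$ by
\[
\Omega=\prod_{i=0}^{n-1}\chi_i,\qquad G(x_n)=\prod_{i=n}^{2n}\chi_i,\qquad\Psi(x_{2n})=\Phi'(x_{3n})\prod_{i=2n+1}^{3n-1}\chi_i .
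\]
Both $G$ and $G\cdot(\Psi\circ g)$ are test functions for $b_n$. Given the blocks, the density of $x_0$ is a translate of $\bar v$. We may thus apply Corollary \ref{cor:smooth} twice:
\begin{align*}
\langle\bar v,\Phi\rangle&\geq\E\ \Omega\,\big(G\cdot\Psi\circ g\big)(x_n)=\E\ \Omega\,J\big(G\cdot\Psi\circ g\big)(x_n)+o(1)\\
&\geq\E\,J(\Psi\circ g)(x_n)-\E(1-\Omega)-\E\ \Omega\,(1-JG(x_n))+o(1)\\
&\geq\E\,J(\Psi\circ g)(x_n)-\E(1-\Omega)-\E\,(1-G(x_n))+o(1).
\end{align*}
By \eqref{eq:loss}, the two subtracted terms add up to at most $(2n+1)\langle\bar v,\beta\rangle+o(1)$.

In the first term we have $x_n=g^{-1}x_{2n}$, and $g$ is independent of $(\Psi,x_{2n})$. The average over $g$ of the conjugates of $J$ is within $R^{A_0-\kappa n}$ of $Q$. So, up to $o(1)$, this term equals
\[
\E\,Q\Psi(x_{2n})=\E\,Q(\Psi\circ g'^{-1})(x_{3n})=\langle\bar v,1-Q\varphi_{f,f'}\rangle,
\]
where $\varphi_{f,f'}$ is defined as the average over the blocks $b_i$ of $1-\Psi\circ g'^{-1}$. This proves \eqref{eq:equi} with $C_*=2n+1$. Finally, $\Psi$ is an average of products of boundedly many factors $\chi$, each of which involves two independent blocks. Lemma \ref{lem:typical} gives $\E\int_X\varphi_{f,f'}\,dm=o(1)$.
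\end{proof}

\subsection{Moving a plaque along an edge}
\label{ss:move}

We now fix the remaining constants, in the following order.
\begin{itemize}
\item Choose $A_2$ such that $\|v_k\|_{\Lip}\leq R^{A_2}$ whenever $k\sqrt\epsilon\leq1$.
\item By Lemma \ref{lem:kernel}, choose $A_3$ such that for every $\varphi:M\to[0,1]$, the function $\beta+Q\varphi$ is within $R^{-A_2-1}$ in $L^2$ of an $R^{A_3}$-Lipschitz function.
\item Let $A=A_2+A_3+2$. Take $C_*$ and $\tau$ from Proposition \ref{prop:equi}, with moreover $\lambda\tau/2>LA$.
\item Put $\zeta=1/(1000C_*)$. Choose $k_0>k_1$ large and $\delta>0$ small in terms of $\zeta$, as required in \eqref{eq:conserved} below.
\end{itemize}
Only then do we choose $\epsilon$, with $k_0\sqrt\epsilon\leq1$, and finally $N$.

Put $F_{f,f'}=\beta+(Q\varphi_{f,f'})\circ f$. For each of these finitely many functions $F$, let $G_F=1_{F>3\delta}\sum_aH^*(\cdot,a)$. As $l\to\infty$, the function $1_{F\leq3\delta}\,J_{\rho_l}G_F$ tends to $0$ in $L^1(m)$. So there is a sequence $l_i\to\infty$ such that
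\[
G^*=\sum_F\sum_i1_{F\leq3\delta}\ J_{\rho_{l_i}}G_F\ \in L^1(m).
\]

\begin{dfn}
A plaque $P$ is \emph{regular} if $G^*\circ\gamma$ is integrable for the volume of $P$, for every $\gamma\in\Gamma$. An $a$-plaque $P$ is \emph{ready} for an edge $f$ if $\theta_P(\Phi_{a,f})\geq19/20$.
\end{dfn}

Descendants of regular plaques are regular.

\begin{prop}
\label{prop:move}
Let $(f,f')$ satisfy \eqref{eq:equi}. Let $P$ be a regular $a$-plaque, ready for $f$, such that $F_{f,f'}\leq3\delta$ almost everywhere on $P$. Then some descendant of $P$ along $f$ is ready for $f'$.
\end{prop}

\begin{proof}
Write $F=F_{f,f'}$, $v=v_{k_0}$, $\chi_f=\chi_f(\cdot,a)$ and $\Phi=\Phi_{c,f'}$. By regularity, $\langle v_{l_i},G_F\rangle=\theta_P(J_{\rho_{l_i}}G_F)$ tends to $0$. Since $F\leq2$, Proposition \ref{prop:trace}(1) gives $\limsup_i\langle v_{l_i},H^*F\rangle\leq C\delta$. Parts (2) and (3) of the same proposition carry this information to the scale $\rho_{k_0}$:
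\begin{equation}
\label{eq:conserved}
\int_{F>\zeta}Zv\,dm\leq\frac1{100}+\frac{144}\zeta\langle v,H^*F\rangle\leq\frac1{100}+\frac C\zeta\Big(\delta+\frac1{k_0}+\frac1R\Big)\leq\frac1{50}.
\end{equation}
As $P$ is ready, Corollary \ref{cor:shadow} gives $\langle v,1-\chi_f\rangle+\langle v,1-Z\rangle\leq1/10+o(1)$. Therefore $\int_{F\leq\zeta}\chi_fv\,dm\geq4/5$.

Let $F_1$ be the $R^{A_3}$-Lipschitz approximation of $F$, so that $\langle v,|F-F_1|\rangle\leq1/R$. Put $v'=v\cdot\min(1,(3-F_1/\zeta)_+)$. Then $\|v'\|_{\Lip}\leq R^A$, $\langle v',\chi_f\rangle\geq1/2$ and $\langle v',F\rangle\leq3\zeta+o(1)$. By \eqref{eq:equi}, the measure $\mu'=f_*(\chi_fv'm)$ satisfies
\[
\mu'(1)\geq1/2,\qquad\mu'(1-\Phi)\leq1/250 .
\]
By the definition of $J_{\rho_{k_0}}$, the measure $v'm$ is an average of measures $\varrho_{\tilde P}$, where $\tilde P$ is a $C\rho_{k_0}$-neighbour of $P$ and $\|\varrho\|\leq R^A$. By Corollary \ref{cor:mixture}, $\mu'$ is within $o(1)$ of a positive combination of measures $\theta_{\tilde P'}$. One of them satisfies $\theta_{\tilde P'}(1-\Phi)\leq1/100$. Here $\tilde P'$ is a $C\e^{5\epsilon N\tau}\rho_{k_0}$-neighbour of a descendant $P'$ of $P$. Corollary \ref{cor:shadow} gives $\theta_{P'}(1-\Phi)\leq1/100+o(1)$, so $P'$ is ready for $f'$.
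\end{proof}

\subsection{Construction of the free group}
\label{ss:free}

\subsubsection{The initial plaques}

Put $\Xi(x)=(Q(x,\cdot),\beta(x))\in L^2(M)\times\R$. This map is equivariant for an isometric action of $\Gamma$ on the target.

\begin{lem}
\label{lem:initial}
There is $X_1\subset X$ with $m(X\setminus X_1)=o(1)$ such that each $x\in X_1$ admits a regular plaque which is ready for at least $99\%$ of the edges, and on which $\Xi=\Xi(x)$ almost everywhere.
\end{lem}

\begin{proof}
We use Section \ref{ss:pesin}. Given a past $\omega$, let $a$ be the block formed by its last $N$ letters. Let $P(\omega,x)$ be the piece of $W^u(\omega,x)$ which is a graph over the ball of radius $3r$ in its tangent space at $x$. Outside a set of pairs $(\omega,x)$ of measure $o(1)$, the following hold. The piece $P(\omega,x)$ is an $a$-plaque, by Remark \ref{rem:adapted}. The $10r$-neighbourhood of $x$ in $W^u(\omega,x)$ lies in the atom of $x$, and the conditional density varies there by a factor at most $2$.

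For fixed $\omega$, the integral of $\theta_{P(\omega,x)}$ over the remaining $x$ is at most $Cm|_X$, as one checks on each atom. By Lemma \ref{lem:typical}, the integral of $\theta_{P(\omega,x)}(1-\E_f\Phi_{a,f})$ over the remaining pairs is therefore $o(1)$. By Markov's inequality, $P(\omega,x)$ is ready for $99\%$ of the edges outside a set of measure $o(1)$. These plaques are almost surely regular, since each $G^*\circ\gamma$ belongs to $L^1(m)$.

The last assertion follows from Hopf's argument. Take an increasing sequence of compact sets, of measure tending to $1$, on which $\Xi$ is continuous. For almost every $\omega$ and almost all $x,x'$ in the same atom, the two backward orbits visit one of these sets with frequency greater than $1/2$. So they visit it simultaneously at arbitrarily large times. The orbits are asymptotic, and the distance between their images under $\Xi$ is constant. Hence $\Xi(x)=\Xi(x')$.
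\end{proof}

We have $\|Q1_X-1_X\|_2\leq\|J1_X-1_X\|_2=o(1)$, so that $\E\int_XQ\varphi_{f,f'}\,dm=o(1)$. For large $N$ we can therefore choose a generic point $x_0\in X$ such that
\begin{equation}
\label{eq:base}
\beta(x_0)\leq\delta,\qquad\Pi1_{X_1}(x_0)\geq0.99,\qquad\E\,\Pi(Q\varphi_{f,f'})(x_0)\leq10^{-5}\delta .
\end{equation}
By \eqref{eq:gap}, we may also assume that $\E\,\xi(g_nx_0)\to\Pi\xi(x_0)$ when $\xi$ is $1_{X_1}$ or one of the $Q\varphi_{f,f'}$.

\subsubsection{A finite graph}

The function $Q(x_0,\cdot)$ lies in the closed sum of the eigenspaces of $Q$ for the non-zero eigenvalues. These spaces are finite-dimensional and invariant. By Lemma \ref{lem:finite}, $Q(x_0,\cdot)$ is within $\delta/2$ of a vector fixed by a normal subgroup $\Gamma'$ of finite index. It follows that each function $\gamma\mapsto Q\varphi_{f,f'}(\gamma x_0)$ varies by at most $\delta$ on each coset of $\Gamma'$.

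We call these cosets \emph{vertices}. A \emph{half-edge} at a vertex $\vx$ is a pair $(\vx,f)$ with $f\in W^\tau$. There are $q=|W|^\tau$ of them at each vertex. The half-edge $(\vx,f)$ ends at $f\vx$, and its \emph{reverse} is $(f\vx,f^{-1})$, where $f^{-1}$ is the inverse word.

A plaque is \emph{attached} to $\vx$ if it is regular and if, for some $\gamma\in\vx$, we have $\Xi=\Xi(\gamma x_0)$ almost everywhere on it. Its descendants along $f$ are then attached to $f\vx$.

Two half-edges $(\vx,e)$ and $(\vx,e')$ form a \emph{legal turn} if both pairs $(f,f')=(e^{-1},e')$ and $(f,f')=(e'^{-1},e)$ satisfy \eqref{eq:equi}, as well as
\[
Q\varphi_{f,f'}(\gamma x_0)\leq2\delta\qquad\text{for all }\gamma\in\vx .
\]
This relation is symmetric. A path of half-edges is \emph{legal} if the reverse of each half-edge forms a legal turn with the next one. Proposition \ref{prop:move} now reads as follows.

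\begin{lem}
\label{lem:legal}
Let $(\vx,f),(f\vx,f')$ be a legal path. A plaque attached to $\vx$ and ready for $f$ has a descendant along $f$ which is attached to $f\vx$ and ready for $f'$.
\end{lem}

A half-edge $(\vx,f)$ is \emph{good} if it forms a legal turn with all but at most $q/100$ half-edges at $\vx$, and if some plaque attached to $\vx$ is ready for $f$. Random words equidistribute in $\Gamma/\Gamma'$. So by \eqref{eq:base} and Markov's inequality, the proportion of illegal turns is at most $2\cdot10^{-5}+o(1)$. For the same reason, at least $99\%$ of the vertices contain an element $\gamma$ with $\gamma x_0\in X_1$. Hence at least $9/10$ of the half-edges are good.

\begin{lem}
\label{lem:eight}
There are four good half-edges $e_1,\dots,e_4$ at one vertex, any two of which form a legal turn, and two legal paths: one from $e_1$ to the reverse of $e_2$, and one from $e_3$ to the reverse of $e_4$.
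\end{lem}

\begin{proof}
Delete the half-edges which are not good, together with their reverses. At least $4/5$ of the half-edges remain. As long as some vertex has fewer than $q/3$ remaining half-edges, delete this vertex, these half-edges and their reverses. Each step removes fewer than $2q/3$ half-edges. So we end with a non-empty graph in which every vertex has degree $\deg\vx\geq q/3$.

Draw an arrow between two remaining half-edges when they form a legal path. Let $\mathcal C$ be a strongly connected component which no arrow leaves, and let $\mathcal V$ be the set of ends of its elements. At each $\vx\in\mathcal V$, at least $\deg\vx-q/100\geq0.97\deg\vx$ half-edges belong to $\mathcal C$. Thus $|\mathcal C|\geq0.97\sum_{\mathcal V}\deg\vx$. The reverses of the elements of $\mathcal C$ are all based in $\mathcal V$, so at least $0.97\deg\vx$ of them are based at some $\vx\in\mathcal V$. At this vertex, more than $q/4$ half-edges belong to $\mathcal C$ together with their reverses. Each of them forms an illegal turn with at most $q/100$ half-edges, so we can choose $e_1,\dots,e_4$ among them one after the other. The two paths exist because $\mathcal C$ is strongly connected.
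\end{proof}

\subsubsection{Conclusion}

Let $\gamma_1,\gamma_2\in\Gamma$ be the products of the edges along the two closed paths of Lemma \ref{lem:eight}. Let $\gamma$ be a non-empty reduced word in $\gamma_1^{\pm1},\gamma_2^{\pm1}$. The reverse of a legal path is legal, and at each junction of two letters the turn is formed by $e_i$ and $e_j$ with $i\neq j$. So $\gamma$ is the product of the edges along a legal path, which can be prolonged by one more half-edge.

The first half-edge of this path is good, so there is an attached plaque $P$ which is ready for it. Applying Lemma \ref{lem:legal} along the path, we obtain a descendant $P'\subset\gamma(P)$. The diffeomorphism $\gamma^{-1}$ strictly contracts the tangent vectors of $P'$. Hence $\gamma\neq\mathrm{id}$.

Thus $\gamma_1$ and $\gamma_2$ generate a free group of rank $2$, contrary to our assumption. All the exponents must therefore vanish, and $\Gamma$ is finite by Section \ref{ss:zero}. This proves Theorem \ref{thm:main}. \qed

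\end{document}
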